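\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\tr}{tr}

\title{Scalar curvature splitting for spin manifolds of every dimension}
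\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete spin manifold with non-negative scalar curvature splits along every area-minimizing hypersurface that is Ricci-flat, parabolic, and of bounded geometry. The first two conditions are necessary for the metric of the hypersurface to force a splitting. It follows that such a manifold is flat if it contains an area-minimizing hypersurface homeomorphic to $\T^{n-1}\times\R$. For $n=2$, this is the splitting theorem of O.~Chodosh, M.~Eichmair, and V.~Moraru \cite{CEM}.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a complete, connected Riemannian manifold of dimension $n+1\geq 3$ whose scalar curvature $R$ is non-negative. O.~Chodosh, M.~Eichmair, and V.~Moraru prove in \cite{CEM} that an orientable such manifold of dimension $3$ is flat as soon as it contains an absolutely area-minimizing cylinder. This settles a question that goes back to D.~Fischer-Colbrie and R.~Schoen \cite{FCS} and to M.~Cai and G.~Galloway \cite{CaiGalloway}. The splitting theorem of J.~Cheeger and D.~Gromoll \cite{CheegerGromoll}, on which this result is modeled, holds in every dimension. One would like to know which area-minimizing hypersurfaces play the role of lines for scalar curvature in general.

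We say that $(M,g)$ \emph{splits along} a two-sided hypersurface $S$ if the normal exponential map is a Riemannian covering of $(M,g)$ by the product $S\times\R$. Area-minimizing always means homologically area-minimizing, which is weaker than absolutely area-minimizing. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a complete, connected spin manifold with non-negative scalar curvature. Let $S\subset M$ be an area-minimizing hypersurface whose induced metric is Ricci-flat, parabolic, and of bounded geometry. Then $(M,g)$ splits along $S$.
\end{theorem}

Only $S$ is required to have bounded geometry. There is no condition on the dimension or on the map $\pi_1(S)\to\pi_1(M)$. We do not assume that $S$ has a parallel spinor, or that its topology obstructs positive scalar curvature. The theorem applies to all complete flat manifolds with at most quadratic volume growth, to the products of closed Ricci-flat manifolds with $\R$ or $\R^2$, and to asymptotically cylindrical Ricci-flat manifolds.

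The assumptions on the metric of $S$ can be replaced by topological ones.

\begin{theorem}\label{thm:top}
Let $(M,g)$ be a complete, connected spin manifold of dimension $n+1$ with non-negative scalar curvature, and let $S\subset M$ be an area-minimizing hypersurface.
\begin{enumerate}[(a)]
\item Assume that $S\times\mathbb{S}^1$ admits no complete metric of positive scalar curvature, and that $S$ has more than one end or has bounded geometry. Then $(M,g)$ is Ricci-flat and splits along $S$.
\item If $S$ is homeomorphic to $\T^{n-1}\times\R$, then $(M,g)$ is flat and splits along $S$.
\end{enumerate}
\end{theorem}

Orientable $3$-manifolds are spin. Thus the case $n=2$ of (b) contains Theorems 1.1 and 3.2 of \cite{CEM} and answers the question in Remark 3.3 there.

The operator $-2\Delta+R_S$ is non-negative on every area-minimizing hypersurface $S$ in $(M,g)$, where $R_S$ is the scalar curvature of $S$. The next result therefore shows that Theorem \ref{thm:main} accounts for \emph{all} induced metrics of bounded geometry that force a spin manifold to split.

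\begin{theorem}\label{thm:sharp}
Let $(S,g_S)$ be a complete, connected, oriented manifold on which $-2\Delta+R_S\geq0$. Assume that $g_S$ is not Ricci-flat or not parabolic. There is a complete metric with non-negative scalar curvature on $S\times\R$ that induces $g_S$ on $S\times\{0\}$, makes this slice absolutely area-minimizing, and does not split along it.
\end{theorem}

For instance, an area-minimizing flat $\T^{n-k}\times\R^k$ forces a spin manifold to be flat exactly when $k\leq2$.

M.~Cai \cite{Cai} proves a local splitting theorem in all dimensions for \emph{closed} area-minimizing hypersurfaces that admit no metric of positive scalar curvature. Non-compact minimizers are treated by M.~Anderson and L.~Rodr\'iguez \cite{AR}, G.~Liu \cite{Liu}, and J.~Espinar and H.~Rosenberg \cite{ER} when the Ricci curvature is non-negative. For scalar curvature, they are treated by A.~Carlotto, O.~Chodosh, and M.~Eichmair \cite{CCE} in asymptotically flat $3$-manifolds, and by H.~Hong and G.~Wang \cite{HW} in $3$-manifolds with boundary. In dimensions up to $7$, J.~Zhu \cite{Zhu} and J.~Chen and H.~Hong \cite{CH} obtain splitting theorems from assumptions on the topology of the \emph{ambient} manifold. The problem of extending \cite{CEM} itself to higher dimensions is raised in \cite{CH}.

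The proof in \cite{CEM} constructs further area-minimizing surfaces near $S$ and shows that they have the right topology. It relies on the short list of possible stable minimal surfaces. In higher dimensions, a nearby minimizer might differ from $S$ by surgeries far away that destroy every obstruction to positive scalar curvature, and it might be singular. Our proof constructs no minimal hypersurfaces. It has two ingredients.

The first brings the area-minimizing property into the spinor method of E.~Witten \cite{Witten}. On one side $X$ of $S$, we solve a Dirac equation with constant mass $h>0$. In a product, the solution is $e^{-h\dist(\cdot,S)}$ times a parallel spinor. The Lichnerowicz formula for this equation has a boundary term $h\int_S|\psi|^2$ of the wrong sign. Area minimization compensates for it exactly:
\[
h\int_S|\psi|^2\leq h\int_X\big|\nabla|\psi|^2\big|\leq\int_X\big|\nabla|\psi|\big|^2+h^2|\psi|^2.
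\]
This is enough when $S$ has a parallel spinor for the induced spin structure. That fails already for a cylinder in a $3$-manifold whose core circle bounds an embedded disk on one side, which is the difficult case in \cite{CEM}.

The second ingredient removes the need for a parallel spinor. One would like to twist by the spinor bundle of $S$, as in the work of M.~Llarull \cite{Llarull}, but there is in general no retraction $X\to S$ with which to pull it back. Instead, we twist by a connection that is a fixed, bounded function of the unknown spinor. The equation becomes non-linear. Because $S$ is Ricci-flat, the new curvature term is quadratic in the deviation from the product solution. It can then be absorbed for a large, fixed value of $h$ that depends only on $S$.

We use the MIT bag boundary condition; see \cite{HMR}. It is known from spectral theory that a large mass can localize the Dirac operator on the boundary \cite{MOP, Flamencourt}. S.~Cecchini and R.~Zeidler \cite{CZ} use Dirac operators with potentials and local boundary conditions to study scalar curvature. The inequality displayed above is a boundary version of J.~Cheeger's coarea argument \cite{Cheeger}. Our boundary data come from a variant of the construction of universal connections by M.~S.~Narasimhan and S.~Ramanan \cite{NR}.

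Our terminology is fixed in Appendix \ref{sec:notions}. Theorem \ref{thm:sharp} is proved in Appendix \ref{sec:examples}.

\section{Tools}

The first lemma is the stability inequality in the form found by R.~Schoen and S.-T.~Yau \cite{SY}. The function $w$ is a first eigenfunction if $S$ is closed and is provided by \cite[Theorem 1]{FCS} otherwise.

\begin{lemma}\label{lem:stable}
Let $S\subset M$ be an area-minimizing hypersurface with second fundamental form $\mathrm{II}$. Then
\[
\int_S(R+|\mathrm{II}|^2)\phi^2\leq\int_S2|\nabla\phi|^2+R_S\phi^2\qquad\text{for all }\phi\in C^\infty_c(S).
\]
There is a smooth function $w>0$ on $S$ with $-2\Delta w+R_Sw\geq0$.
\end{lemma}

The next lemma is needed only for Theorem \ref{thm:top}. Part (a) is due to J.~Kazdan \cite{Kazdan}, and to J.-P.~Bourguignon in the closed case. Part (b) is a case of the theorem of M.~Gromov and H.~B.~Lawson on $\Lambda^2$-enlargeable manifolds \cite[Theorem 6.12]{GL}.

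\begin{lemma}\label{lem:psc}
Let $Y$ be a connected manifold of dimension $n+1\geq3$.
\begin{enumerate}[(a)]
\item If $Y$ admits no complete metric of positive scalar curvature, then every complete metric of non-negative scalar curvature on $Y$ is Ricci-flat.
\item If $Y$ is spin and has a proper map of non-zero degree to $\T^n\times\R$, then $Y$ admits no complete metric of positive scalar curvature.
\end{enumerate}
\end{lemma}

Apart from stability, we use the area-minimizing property only through the following inequality.

\begin{lemma}\label{lem:trace}
Let $S$ be an area-minimizing hypersurface in an oriented manifold $(M,g)$. There is a connected Riemannian covering $\tilde M\to M$ to which $S$ lifts as a separating hypersurface. If $X$ is the closure of either component of $\tilde M\setminus S$, then
\begin{equation}\label{eq:trace}
\int_Sf\leq\int_X|\nabla f|\qquad\text{for all }0\leq f\in C_c^\infty(X).
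\end{equation}
\end{lemma}

\begin{proof}
If $S$ separates, let $\tilde M=M$. Otherwise, cut $M$ along $S$ and glue copies of the result, indexed by $\mathbb Z$, end to end. For almost every $t>0$, the set $\Omega=\{f\geq t\}$ is a compact manifold with corners, bounded by $\Omega\cap S$ and $\{f=t\}$. Replacing $\Omega\cap S$ by the projection of $\{f=t\}$ changes $S$ by the boundary of a compact chain in $M$. Hence $\area(\Omega\cap S)\leq\area(\{f=t\})$. Integrate in $t$ and use the coarea formula.
\end{proof}

For the rest of this section, $X$ is a complete, connected spin manifold of dimension $n+1$ with $R\geq0$ and with totally geodesic boundary $S$. Let $\nu$ be the inward unit normal. Indices refer to an orthonormal frame $e_0,\dots,e_n$. In boundary terms, we take $e_0=\nu$.

Let $\Cl$ be the real Clifford algebra with generators $\gamma_0,\dots,\gamma_n$ and relations $\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}$. We declare its standard monomial basis orthonormal, so that left multiplication by $\gamma_j$ is self-adjoint. The group $G=\Spin(n+1)$ lies in the even part of $\Cl$ and acts faithfully and isometrically by left multiplication. Let $E\to X$ be the associated bundle, with spin connection $\nabla$ and curvature $\cR_{jk}=\nabla_j\nabla_k-\nabla_k\nabla_j$. Its complexification is a sum of the usual spinor bundles, on which the usual Clifford multiplication is $i\gamma$. We recall from \cite[Section 3.1]{Friedrich} that
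\begin{equation}\label{eq:ricci}
\sum_k\gamma_k\cR_{kl}=\frac12\sum_k\Ric_{kl}\gamma_k.
\end{equation}
Along $S$, we write $\psi=\psi^++\psi^-$ where $\gamma(\nu)\psi^\pm=\pm\psi^\pm$. The corresponding subbundles $E^\pm$ are parallel along $S$. Let
\[
D=\sum_{j=0}^n\gamma_j\nabla_j,\qquad B=\gamma_0\sum_{k=1}^n\gamma_k\nabla_k,\qquad Q(T)=\Big|\sum_j\gamma_jT_j\Big|^2-|T|^2=\sum_{j\neq k}\la T_j,\gamma_j\gamma_kT_k\ra.
\]
In this notation, the formulas of Green and Lichnerowicz read as follows.

\begin{lemma}\label{lem:formulas}
For every smooth, compactly supported section $\psi$ of $E$,
\begin{align}
2\int_X\la D\psi,\psi\ra&=\int_S|\psi^-|^2-|\psi^+|^2,\label{eq:green}\\
\int_XQ(\nabla\psi)&=\frac14\int_XR|\psi|^2-2\int_S\la B\psi^+,\psi^-\ra.\label{eq:lich}
\end{align}
\end{lemma}

\begin{proof}
The vector field with components $\la\gamma_j\psi,\psi\ra$ has divergence $2\la D\psi,\psi\ra$. By \eqref{eq:ricci}, the vector field with components $\sum_{k\neq j}\la\psi,\gamma_j\gamma_k\nabla_k\psi\ra$ has divergence $Q(\nabla\psi)-\frac14R|\psi|^2$. Its normal component is $\la\psi,B\psi\ra$. The operator $B$ is formally self-adjoint on $S$ and interchanges $E^+$ and $E^-$.
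\end{proof}

We will work with sequences of spinors. Let $\V=\Hom(\ell^2,\Cl)$, with the inner product $\la\xi,\eta\ra=\tr(\xi\eta^*)$, and let $\bE=\Hom(\ell^2,E)$ be the associated bundle. A section of $\bE$ is a square-summable sequence of sections of $E$, and the operators above act entry by entry. A \emph{test section} is a smooth, compactly supported section with finitely many non-zero entries. It need not vanish on $S$. Let $\cW$ be the completion of the space of test sections with respect to
\[
\|\Psi\|_{\cW}^2=\int_X|\nabla\Psi|^2+(1+R)|\Psi|^2+\int_S|\Psi|^2.
\]
Let $\cW_0$ be the closure in $\cW$ of the test sections with $\Psi^+=0$ on $S$.

\begin{lemma}\label{lem:linear}
For every $h>0$, the operator $D+h:\cW_0\to L^2(X,\bE)$ is an isomorphism. Its inverse has norm at most $1/h$ as an operator on $L^2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:formulas} and density, we have for $\Psi\in\cW_0$ that
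\[
\int_X|D\Psi+h\Psi|^2=\int_X|\nabla\Psi|^2+\Big(h^2+\frac R4\Big)|\Psi|^2+h\int_S|\Psi|^2.
\]
It remains to show that the range is dense. Let $\varphi$ be an entry of a section orthogonal to the range. Then $\varphi\in L^2$ is a weak solution of $D\varphi=h\varphi$ with $\varphi^-=0$ on $S$. This is a local elliptic boundary condition, so $\varphi$ is locally of class $W^{1,2}$ up to the boundary; see \cite{HMR} and \cite[Section 7]{BB}. This regularity statement is local and does not require $S$ to be compact. Applying \eqref{eq:green} to $\chi\varphi$, where $0\leq\chi\leq1$ has compact support, gives
\[
h\int_X\chi^2|\varphi|^2\leq\int_X|\nabla\chi|\,|\varphi|^2.
\]
By completeness, we can let $\chi\to1$ with $\sup|\nabla\chi|\to0$. Thus $\varphi=0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:top}}

We begin with Theorem \ref{thm:main}. Since $R_S=0$ and $S$ is parabolic, Lemma \ref{lem:stable} shows that $S$ is totally geodesic. Let $X\subset\tilde M$ be one of the two sides of $S$ in Lemma \ref{lem:trace}. We will show that $\nu$ extends to a parallel vector field on $X$.

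In a spin frame, an element of $\bE$ is represented by an element of $\V$. A $G$-equivariant function on $\V$ can therefore be applied to sections of $\bE$ at any point of $X$. Let $\U$ be the unit sphere of $\V$. In Lemma \ref{lem:data} below, we construct a smooth section $\Theta$ of $\bE|_S$ and smooth functions $A_0,\dots,A_n,\rho$ on $\U$ with the following properties. Here $\cM\subset\V$ is the set of all representatives of $\Theta$, at all points of $S$ and in all spin frames, and $\delta(\xi)=\dist(\xi,\cM)$.
\begin{enumerate}[(i)]
\item We have $|\Theta|=1$ and $\Theta^-=0$. On each compact set, only finitely many entries of $\Theta$ are non-zero.
\item Each $A_j(\xi)$ is a skew-adjoint operator on $\V$ that commutes with $\gamma_0,\dots,\gamma_n$. Both $A_j$ and $dA_j$ are uniformly bounded in the operator norm. With $A_v=\sum_jv_jA_j$, we have $A_{av}(a\xi)=A_v(\xi)$ for $a\in G$ and $v\in\R^{n+1}$.
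\item We have $\nabla_v\Theta+A_v(\Theta)\Theta=0$ for all $v\in TS$.
\item The function $\rho$ is real-valued and $G$-invariant, $d\rho$ is bounded, and $C^{-1}\delta^2\leq\rho\leq C\delta^2$.
\item Given $\xi\in\U$ and $\zeta_0,\dots,\zeta_n\in T_\xi\U$, let
\[
\tau_j=\zeta_j+A_j\xi\qquad\text{and}\qquad F=\sum_{j\neq k}\gamma_j\gamma_k\big(dA_k(\zeta_j)+A_jA_k\big),
\]
where all functions are evaluated at $\xi$. Then
\[
|\la\xi,F\xi\ra|+\sum_j|d\rho(\zeta_j)|\leq C\delta\,(\delta+|\tau|).
\]
\end{enumerate}
From now on, $C$ denotes a constant that depends only on these data.

\medskip
\emph{The equation.} Define $N(\Psi)=\sum_j\gamma_jA_j(\Psi/|\Psi|)\Psi$ and $N(0)=0$. By (ii), $N$ is a Lipschitz map of $\V$. Let $h$ be larger than its Lipschitz constant, and let $0\leq\phi\in C_c^\infty(S)$. By (i), $\phi\Theta$ extends to a test section $\Psi_0$. By Lemma \ref{lem:linear}, the map
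\[
\Phi\mapsto-(D+h)\Psi_0-N\big(\Psi_0+(D+h)^{-1}\Phi\big)
\]
is a contraction of $L^2(X,\bE)$. Its fixed point gives $\Psi\in\Psi_0+\cW_0$ with
\begin{equation}\label{eq:dirac}
D\Psi+N(\Psi)+h\Psi=0\ \text{ in }X,\qquad\Psi^+=\phi\Theta\ \text{ on }S.
\end{equation}

Let $u=|\Psi|$. Where $u>0$, let $\xi=\Psi/u$ and $\zeta_j=\nabla_j\xi$. We evaluate $A_j,\rho,\delta$ at $\xi$ and define $\tau$ and $F$ as in (v). Put
\[
T_j=\nabla_j\Psi+A_j\Psi=(\nabla_ju)\,\xi+u\,\tau_j.
\]
On $\{u=0\}$, where $\nabla\Psi=0$ almost everywhere, we set all of these quantities equal to zero. Since $\tau_j\perp\xi$, and since $\sum_j\gamma_jT_j=-h\Psi$ by \eqref{eq:dirac},
\begin{equation}\label{eq:QT}
Q(T)=h^2u^2-|\nabla u|^2-u^2|\tau|^2.
\end{equation}
As $T\in L^2$, the quantity
\[
\cE=\int_Xu^2|\tau|^2+\int_X\big(|\nabla u|-hu\big)^2+2h\int_S|\Psi^-|^2
\]
is finite. We claim that, if $h$ is large depending only on the data (i)--(v), then
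\begin{equation}\label{eq:key}
\cE\leq\frac8h\int_S|\nabla\phi|^2.
\end{equation}

\medskip
\emph{The integral inequality.} Consider the vector fields $V$ and $Y$ with components
\[
V_j=\la\gamma_j\Psi,\Psi\ra,\qquad Y_j=\sum_{k\neq j}\la\Psi,\gamma_j\gamma_kA_k\Psi\ra.
\]
Each of $u^2$, $V$, $Y$, and $\rho V$ is an equivariant $C^1$ function of $\Psi$ that is homogeneous of degree two, with derivative bounded by $C|\Psi|$. Such a function defines a continuous map from $\cW$ to $W^{1,1}(X)$ and to $L^1(S)$. By approximation with test sections, we may therefore use the chain rule and the divergence theorem for these fields, and we may take $f=u^2$ in \eqref{eq:trace}. Also, \eqref{eq:lich} holds for $\Psi$, because the approximating sections can be chosen with $\Psi^+=\phi\Theta$.

Note that $|V|\leq u^2$. Since $\gamma_jA_j$ is skew-adjoint, \eqref{eq:dirac} gives
\begin{equation}\label{eq:current}
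\Div V=-2hu^2\qquad\text{and hence}\qquad2h\int_Xu^2=\int_Su^2-2|\Psi^-|^2.
\end{equation}
For $j\neq k$, the operator $\gamma_j\gamma_kA_k$ is self-adjoint. It follows that
\begin{align*}
Q(T)-Q(\nabla\Psi)&=\sum_{j\neq k}2\la\nabla_j\Psi,\gamma_j\gamma_kA_k\Psi\ra-\la\Psi,\gamma_j\gamma_kA_jA_k\Psi\ra,\\
\Div Y&=\sum_{j\neq k}2\la\nabla_j\Psi,\gamma_j\gamma_kA_k\Psi\ra+\la\Psi,\gamma_j\gamma_k\,dA_k(\zeta_j)\Psi\ra.
\end{align*}
Thus $Q(T)=Q(\nabla\Psi)+\Div Y-u^2\la\xi,F\xi\ra$. On $S$, we have $Y_0=2\sum_{k\geq1}\la\gamma_0\gamma_kA_k\Psi^+,\Psi^-\ra$. Integrating and using \eqref{eq:lich} and \eqref{eq:QT}, we find
\begin{equation}\label{eq:identity}
\int_Xu^2|\tau|^2+|\nabla u|^2-h^2u^2+\frac R4u^2=\int_Xu^2\la\xi,F\xi\ra+2\int_S\la b,\Psi^-\ra,
\end{equation}
where
\[
b=\gamma_0\sum_{k=1}^n\gamma_k\big(\nabla_k+A_k(\xi)\big)(\phi\Theta).
\]
We now use that $S$ minimizes area. By \eqref{eq:current} and \eqref{eq:trace},
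\begin{align*}
\int_X|\nabla u|^2-h^2u^2&=\int_X\big(|\nabla u|-hu\big)^2+h\Big(\int_X|\nabla u^2|-\int_Su^2\Big)+2h\int_S|\Psi^-|^2\\
&\geq\int_X\big(|\nabla u|-hu\big)^2+2h\int_S|\Psi^-|^2.
\end{align*}
As $R\geq0$, the left-hand side of \eqref{eq:identity} is at least $\cE$. With $I=\int_Xu^2\delta^2$, property (v) yields
\begin{equation}\label{eq:almost}
\cE\leq C\big(I+\sqrt{I\cE}\big)+2\int_S|b|\,|\Psi^-|.
\end{equation}

\medskip
\emph{The error terms.} On $S$, we have $\Psi=\phi\Theta+\Psi^-$ and $\phi\leq u\leq\phi+|\Psi^-|$. Therefore
\begin{equation}\label{eq:bdry}
u\,\delta\leq u\,|\xi-\Theta|=|\Psi^--(u-\phi)\Theta|\leq2|\Psi^-|.
\end{equation}
By (iii),
\[
\big(\nabla_k+A_k(\xi)\big)(\phi\Theta)=(\nabla_k\phi)\Theta+\phi\big(A_k(\xi)-A_k(\Theta)\big)\Theta.
\]
With (ii) and \eqref{eq:bdry}, this gives $|b|\leq|\nabla\phi|+C|\Psi^-|$.

To estimate $I$, we apply the divergence theorem to $\rho V$. By \eqref{eq:current},
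\[
2h\int_X\rho\,u^2=\int_S\rho\,\la V,\nu\ra+\int_X\sum_jV_j\,d\rho(\zeta_j).
\]
Using (iv), (v), and \eqref{eq:bdry}, we obtain
\[
hI\leq C\int_S|\Psi^-|^2+C\big(I+\sqrt{I\cE}\big)\leq\frac Ch\,\cE+\Big(C+\frac h4\Big)I.
\]
Hence $I\leq Ch^{-2}\cE$ when $h$ is large. Now \eqref{eq:almost} becomes
\[
\cE\leq\frac Ch\,\cE+2\Big(\int_S|\nabla\phi|^2\Big)^{1/2}\Big(\frac{\cE}{2h}\Big)^{1/2}.
\]
This proves \eqref{eq:key} once $h\geq2C$. We fix such an $h$.

\medskip
\emph{The limit.} Since $S$ is parabolic, there are $0\leq\phi_i\in C_c^\infty(S)$ that are eventually equal to $1$ on every compact set and satisfy $\int_S|\nabla\phi_i|^2\to0$. Let $\Psi_i$ be the corresponding solutions of \eqref{eq:dirac}. By \eqref{eq:key}, $\cE_i\to0$. Consider
\[
v_i=\frac{u_i^2}{1+u_i^2}\qquad\text{and}\qquad U_i=\frac{V(\Psi_i)}{1+u_i^2}.
\]
These are smooth functions of $\Psi_i$ with bounded derivatives, and $|U_i|\leq v_i\leq\min\{1,u_i\}$. Where $u_i>0$, the components of $U_i/v_i$ are $\la\gamma_k\xi,\xi\ra$. Since $\gamma_kA_j$ is skew-adjoint, $\nabla_j\la\gamma_k\xi,\xi\ra=2\la\gamma_k\tau_j,\xi\ra$. Consequently, there are functions $\varepsilon_i\to0$ in $L^2(X)$ such that
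\[
|\nabla v_i|\leq2hv_i+\varepsilon_i,\qquad|\nabla U_i|\leq|\nabla v_i|+\varepsilon_i,\qquad|v_i\nabla U_i-dv_i\otimes U_i|\leq\varepsilon_i.
\]
A subsequence of $(v_i,U_i)$ converges to a limit $(v,U)$, weakly in $W^{1,2}$ and strongly in $L^2$ on compact subsets of $X$. The limit satisfies
\[
|\nabla v|\leq2hv\qquad\text{and}\qquad v\,\nabla U=dv\otimes U.
\]
On $S$, we have $\Psi_i\to\Theta$ locally in $L^2$, and $V(\Theta)=\nu$ by (i). Thus $v=1/2$ and $U=\nu/2$ on $S$. For every $\varepsilon>0$, the function $\log(v+\varepsilon)$ is $2h$-Lipschitz. It follows that $v\geq\frac12e^{-2h\dist(\cdot,S)}>0$. Hence $U/v$ is a parallel vector field on $X$ that equals $\nu$ on $S$.

The same argument applies on the other side of $S$. After reversing the sign of one of them, the two vector fields agree on $S$. Together they form a weakly parallel, and hence smooth, unit vector field on $\tilde M$ that is normal to $S$. Its flow consists of isometries and its orbits are geodesics. The normal exponential map $S\times\R\to\tilde M\to M$ is therefore a local isometry. As $S\times\R$ is complete, this map is a covering. \qed

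\begin{lemma}\label{lem:data}
Let $X$ be a spin manifold whose boundary $S$ is totally geodesic, connected, complete, Ricci-flat, and of bounded geometry. There are $\Theta$, $A_0,\dots,A_n$, and $\rho$ that satisfy (i)--(v).
\end{lemma}

\begin{proof}
\emph{The section $\Theta$.} By elliptic regularity for Einstein metrics, each covariant derivative of the curvature of $S$ is bounded. Choose a small $r\in(0,1/3)$ and points $x_a\in S$ such that the balls $B_r(x_a)$ cover $S$ and the balls $O_a=B_{3r}(x_a)$ have bounded overlap. Let $y_a^1,\dots,y_a^n$ be normal coordinates on $O_a$. Choose $0\leq\chi_a\in C_c^\infty(O_a)$ equal to $1$ on $B_r(x_a)$, with derivatives bounded independently of $a$. Let $\bar\chi_a=\chi_a/(\sum_{a'}\chi_{a'}^2)^{1/2}$.

Let $m$ be the rank of $E^+$. The connection on $E^+$ is induced by the Levi-Civita connection of $S$. Radial parallel transport gives orthonormal frames $\sigma_a:\R^m\to E^+$ over $O_a$. Fix a basis $(J_\kappa)$ of $\mathfrak{so}(m)$ and write
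\[
\nabla\sigma_a=\sigma_a\omega_a,\qquad\omega_a=\sum_{\mu,\kappa}\omega_{a\mu\kappa}\,dy_a^\mu\,J_\kappa.
\]
The functions $\omega_{a\mu\kappa}$ and their derivatives are bounded independently of $a$. Let $q$ be the number of pairs $(\mu,\kappa)$, let $L>2q\sup|\omega_{a\mu\kappa}|$, and put
\[
\sigma^\pm_{a\mu\kappa}=\sigma_a\exp(\mp Ly_a^\mu J_\kappa),\qquad c^\pm_{a\mu\kappa}=\frac1{2q}\pm\frac{\omega_{a\mu\kappa}}{2L}\geq\frac1{4q}.
\]
For each $a$, the weights $c^\pm_{a\mu\kappa}$ sum to $1$, and
\[
\sum_{\mu,\kappa,\pm}c^\pm_{a\mu\kappa}(\nabla\sigma^\pm_{a\mu\kappa})(\sigma^\pm_{a\mu\kappa})^*=\sum_{\mu,\kappa,\pm}c^\pm_{a\mu\kappa}\,\sigma_a\big(\omega_a\mp L\,dy_a^\mu J_\kappa\big)\sigma_a^*=0.
\]
Let $\Theta_0$ be the row whose blocks are the maps $\bar\chi_a(c^\pm_{a\mu\kappa}/m)^{1/2}\sigma^\pm_{a\mu\kappa}$.

Next, let $f=(f_\lambda):S\to\ell^2$ be the unit vector obtained by normalizing
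\[
\big(\chi_a,\ \chi_a(1+y_a^1),\ \dots,\ \chi_a(1+y_a^n)\big)_a.
\]
Its entries are non-negative. On $B_r(x_a)$, the first entry of the $a$-th group is bounded below, and the ratios of the entries in this group determine the coordinates $y_a^\mu$. Hence there is $c>0$ with
\begin{equation}\label{eq:f}
|f(x)-f(x')|\geq c\min\{1,\dist(x,x')\}\qquad\text{for all }x,x'\in S.
\end{equation}
Let $\Theta$ be the row with blocks $f_\lambda\Theta_0$, padded with zeros if it is finite. Each covariant derivative of $\Theta$ is bounded, (i) holds, and
\begin{equation}\label{eq:Theta}
\Theta\Theta^*=\frac{1+\gamma(\nu)}{2m},\qquad(\nabla\Theta)\Theta^*=0.
\end{equation}

\medskip
\emph{The set $\cM$.} Let $P\to S$ be the restriction of the principal $G$-bundle of $X$. The metric of $S$, the connection, and a bi-invariant metric on $G$ give $P$ a metric of bounded geometry. We view $\Theta$ as an equivariant map $P\to\V$. Its image is $\cM$, and each of its derivatives is bounded. We claim that, for some $c>0$,
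\begin{equation}\label{eq:embed}
|\Theta(p)-\Theta(p')|\geq c\min\{1,\dist(p,p')\}\qquad\text{for all }p,p'\in P.
\end{equation}
Odd elements of $\Cl$ act with trace zero. By \eqref{eq:Theta}, we thus have for $a\in G$ that
\[
|\Theta(p)-a\Theta(p)|^2=\frac1{2m}\tr\big((1-a)^*(1-a)\big).
\]
As $G$ is compact and acts faithfully, \eqref{eq:embed} holds for points in the same fiber. In general, let $p,p'$ lie over $x,x'$ and suppose that $\varepsilon=|\Theta(p)-\Theta(p')|$ is small. The blocks of $\Theta(p)$ have norms $f_\lambda(x)$, so \eqref{eq:f} gives $\dist(x,x')\leq C\varepsilon$. Parallel transport of $p'$ to the fiber over $x$ moves both $p'$ and $\Theta(p')$ by at most $C\varepsilon$. The claim follows.

In particular, $\Theta:P\to\V$ is an embedding with $|d\Theta(t)|\geq c|t|$. For $\xi\in\V$ and small $\varepsilon$, the points $p$ with $|\xi-\Theta(p)|<\varepsilon$ lie in a ball of radius $C\varepsilon$ about any one of them. On this ball, $|\xi-\Theta(\cdot)|^2$ is uniformly convex. By the implicit function theorem, there is $\delta_0>0$ such that the nearest point projection $\pi:\{\delta<3\delta_0\}\to\cM$ is well-defined and smooth, with bounded first and second derivatives. It is $G$-equivariant.

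\medskip
\emph{The operators $A_j$ on $\cM$.} Since $S$ is totally geodesic, $P$ and its connection are the same as for the slice $S\times\{0\}$ in the Ricci-flat product $S\times\R$. In the rest of the proof, covariant derivatives and curvature refer to this product, and $\Theta$ is extended to be constant along $\R$. Define skew-adjoint operators $\alpha_j$ on $\ell^2$ and $A_j$ on $\V$ by
\[
\alpha_j=m\big((\nabla_j\Theta)^*\Theta-\Theta^*\nabla_j\Theta\big),\qquad A_j\eta=\eta\circ\alpha_j.
\]
These are the components of $1$-forms, and so they are equivariant functions on $P\cong\cM$. By \eqref{eq:Theta},
\begin{equation}\label{eq:parallel}
\nabla_j\Theta+\Theta\alpha_j=0,\qquad\alpha_j\Theta^*=(\nabla_j\Theta)^*,\qquad\Theta\alpha_j\Theta^*=0.
\end{equation}
This proves (iii). It also shows that $A_j\theta\in T_\theta\cM$ for $\theta\in\cM$.

Ricci-flatness gives two identities. First, the operator
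\[
F^0=\sum_{j\neq k}\gamma_j\gamma_k(\nabla_jA_k+A_jA_k)=\sum_{j<k}\gamma_j\gamma_k\big(\nabla_jA_k-\nabla_kA_j+[A_j,A_k]\big)
\]
is self-adjoint. As $\Theta$ is parallel for $\nabla+A$, the curvature of this connection annihilates $\Theta$. With \eqref{eq:ricci}, we get
\begin{equation}\label{eq:first}
F^0\Theta=-\sum_{j<k}\gamma_j\gamma_k\cR_{jk}\Theta=0.
\end{equation}
Second, we claim that for each fixed $j$,
\begin{equation}\label{eq:second}
\sum_{k\neq j}\la\theta,\gamma_j\gamma_k\,dA_k(t)\,\theta\ra=0\qquad\text{for all }\theta\in\cM\text{ and }t\in T_\theta\cM.
\end{equation}
If $t$ is tangent to the $G$-orbit of $\theta$, then $dA_k(t)$ is a linear combination of the $A_l(\theta)$ by equivariance. Each term then vanishes by the last identity in \eqref{eq:parallel}. It remains to consider $t=\nabla_l\Theta$, for which $dA_k(t)=\nabla_lA_k$. We differentiate the first identity in \eqref{eq:parallel} and then use the derivative of $(\nabla_l\Theta)\Theta^*=0$ to find
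\[
\Theta(\nabla_l\alpha_k)\Theta^*=-(\nabla_l\nabla_k\Theta)\Theta^*-(\nabla_l\Theta)(\nabla_k\Theta)^*=\cR_{kl}\Theta\Theta^*.
\]
The left-hand side of \eqref{eq:second} is therefore
\[
\sum_{k\neq j}\la\gamma_j\gamma_k\cR_{kl}\Theta,\Theta\ra=\Big\la\gamma_j\sum_k\gamma_k\cR_{kl}\Theta,\Theta\Big\ra-\la\cR_{jl}\Theta,\Theta\ra.
\]
The first term vanishes by \eqref{eq:ricci}, and the second because $\cR_{jl}$ is skew-adjoint.

\medskip
\emph{The extension to $\U$.} Let $\beta$ be a smooth function of $\delta^2$ with values in $[0,1]$ that is $1$ for $\delta\leq\delta_0$ and $0$ for $\delta\geq2\delta_0$. Set
\[
A_j(\xi)=\beta\,A_j(\pi(\xi)),\qquad\rho=\beta\,\delta^2+1-\beta.
\]
Since $\delta\leq2$ on $\U$, (ii) and (iv) hold. The left-hand side in (v) is at most $C(1+|\tau|)$, which proves (v) when $\delta\geq\delta_0$.

Assume that $\delta<\delta_0$. Write $\xi=\theta+\eta$, where $\theta=\pi(\xi)$, $\eta\perp T_\theta\cM$, and $|\eta|=\delta$. Then $\la\eta,A_j\theta\ra=\la\eta,A_j\eta\ra=0$, so that
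\[
|d\rho(\zeta_j)|=2|\la\eta,\zeta_j\ra|=2|\la\eta,\tau_j\ra|\leq2\delta|\tau|.
\]
Let $t_j=d\pi_\xi(\zeta_j)+A_j\theta\in T_\theta\cM$. We have $\zeta_j=\tau_j-A_j\eta-A_j\theta$ and $d\pi_\xi(A_j\theta)=A_j\theta+O(\delta)$. Thus $|t_j|\leq C(\delta+|\tau|)$. By \eqref{eq:parallel}, $d\pi_\xi(\zeta_j)=\nabla_j\Theta+t_j$, and hence
\[
F=F^0+F^1,\qquad\text{where}\qquad F^1=\sum_{j\neq k}\gamma_j\gamma_k\,dA_k|_\theta(t_j).
\]
Since $F^0$ is self-adjoint, \eqref{eq:first} gives $|\la\xi,F^0\xi\ra|=|\la\eta,F^0\eta\ra|\leq C\delta^2$. By \eqref{eq:second}, $\la\theta,F^1\theta\ra=0$. It follows that $|\la\xi,F^1\xi\ra|\leq C\delta\,\|F^1\|\leq C\delta(\delta+|\tau|)$. This proves (v).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
(a) Let $w>0$ be any smooth function on $S$ with $-2\Delta w+R_Sw\geq0$. There is one by Lemma \ref{lem:stable}. The metric $\hat g=g|_S+w^2dt^2$ on $S\times\mathbb S^1$ is complete, and its scalar curvature is $R_S-2\Delta w/w\geq0$. By Lemma \ref{lem:psc}, it is Ricci-flat. This means that $\Delta w=0$ and $w\Ric_S=\nabla^2w$.

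Thus $\log w$ is harmonic for $\hat g$. Its Hessian in the unit direction of the circle is $e=|\nabla\log w|^2$, so the Bochner formula gives $\Delta_{\hat g}e\geq2e^2$. The function $z=(1+e)^{-1/2}$ then satisfies
\[
z\,\Delta_{\hat g}z\leq3|\nabla z|^2-\frac{e^2}{(1+e)^2}.
\]
By the Omori--Yau maximum principle \cite{Yau}, there is a sequence of points along which $z\to\inf z$, $|\nabla z|\to0$, and $\liminf\Delta_{\hat g}z\geq0$. This forces $\sup e=0$.

Hence $w$ is constant and $S$ is Ricci-flat. As $w$ was arbitrary, every smooth positive superharmonic function on $S$ is constant, so $S$ is parabolic. If $S$ has more than one end, then by \cite{CheegerGromoll} it is isometric to $S_0\times\R$ with $S_0$ closed. In particular, it has bounded geometry. Theorem \ref{thm:main} applies in both cases.

(b) The hypersurface $S$ inherits a spin structure, and $S\times\mathbb S^1$ is homeomorphic to $\T^n\times\R$. By Lemma \ref{lem:psc}, part (a) applies. The closed Ricci-flat manifold $S_0$ is aspherical, and so it is flat by \cite{CheegerGromoll}.
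\end{proof}

\begin{remark}
If $S$ is parabolic and has a non-zero parallel spinor for the induced spin structure, then Theorem \ref{thm:main} holds without the assumption of bounded geometry. We take for $\Theta$ a parallel unit section of $E^+$ and let $A=0$. Then $F=0$ and $|b|=|\nabla\phi|$, so \eqref{eq:key} follows from \eqref{eq:identity} for every $h>0$.
\end{remark}

\begin{remark}
The proof needs the spin structure on $M$. It leaves open whether Theorems \ref{thm:main} and \ref{thm:top} extend to non-spin manifolds of dimension at least $4$.
\end{remark}

\appendix

\section{Terminology}\label{sec:notions}

Hypersurfaces in this paper are smooth, connected, oriented, properly embedded, and without boundary, and they lie in oriented manifolds.

A hypersurface $S\subset M$ is \emph{absolutely area-minimizing} if, for every pre-compact open set $O\subset M$, its mass in $O$ does not decrease when an integral $n$-cycle with compact support in $O$ is added to it. It is \emph{homologically area-minimizing} if this holds for those cycles that bound an integral current with compact support in $O$. By the standard smoothing of cycles of codimension one, it is equivalent to test with embedded hypersurfaces, as is done in \cite[Appendix A]{CEM}.

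A complete manifold has \emph{bounded geometry} if its sectional curvature is bounded and its injectivity radius is positive.

A complete, connected manifold $S$ is \emph{parabolic} if every smooth positive superharmonic function on it is constant. Equivalently, there are $0\leq\phi_i\in C_c^\infty(S)$, eventually equal to $1$ on each compact set, with $\int_S|\nabla\phi_i|^2\to0$. Closed manifolds and complete manifolds with at most quadratic volume growth are parabolic. We refer to \cite{Grigoryan} for these facts.

\section{Manifolds that do not split}\label{sec:examples}

We prove Theorem \ref{thm:sharp}. Consider metrics $g_s+w_s^2\,ds^2$ on $S\times\R$, where $g_0=g_S$, the $w_s$ are positive functions on $S$, and all $g_s$ have the same volume form. The pull-back of this form calibrates the slices, so they are absolutely area-minimizing. The scalar curvature is
\begin{equation}\label{eq:scal}
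R=R(g_s)-\frac{2\Delta_{g_s}w_s}{w_s}-\frac{|\partial_sg_s|^2}{4w_s^2}.
\end{equation}

Assume first that there is a non-constant smooth $w>0$ with $-2\Delta w+R_Sw\geq0$. Then $g_S+w^2ds^2$ is complete and has $R\geq0$. If it split along $S\times\{0\}$, the sectional curvatures of the planes containing $\partial_s$ would vanish there. This means that $\nabla^2w=0$, which is impossible for a non-constant positive function on a complete manifold.

Assume now that all such $w$ are constant. At least one exists, as in Lemma \ref{lem:stable}, so $R_S\geq0$. If $R_S$ were positive somewhere, we could perturb the constant there. Thus $R_S=0$ and $S$ is parabolic. By hypothesis, $S$ is then not Ricci-flat.

Choose $0\leq\chi\in C_c^\infty(S)$ with $\chi\Ric_S\not\equiv0$, and let $K$ be its support. Since $\Ric_S$ is trace-free, the metrics
\[
g(t)=g_S\big(e^{-t\chi\Ric_S}\,\cdot\,,\,\cdot\,\big)
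\]
all have the same volume form. The derivative $\dot R$ of their scalar curvature at $t=0$ is supported in $K$, and $\int_S\dot R=\int_S\chi|\Ric_S|^2>0$. Choose $0\leq\kappa\in C_c^\infty(S)$ that is positive on $K$ and has the same integral as $\dot R$.

There is a bounded smooth function $z$ with $-2\Delta z+\dot R=\kappa$. This is clear if $S$ is closed. Otherwise, we solve the Neumann problem on an exhaustion by smooth connected domains $\Omega_i$, where $\Omega_1$ contains the support of $\kappa$. We normalize the solutions to have mean zero on $\Omega_1$. The Poincar\'e inequality on $\Omega_1$ bounds their energies, so they are locally bounded by elliptic estimates. By the maximum principle, their extrema are attained in $\overline{\Omega}_1$. A subsequence converges to the required function.

For small $t$, we have
\[
\big(-2\Delta_{g(t)}+R(g(t))\big)(1+tz)=t\kappa+O(t^2),
\]
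with an error term supported in $K$. Let $t(s)=\varepsilon\sin^2s$, so that $t'(s)^2\leq4\varepsilon\,t(s)$. With $g_s=g(t(s))$ and $w_s=1+t(s)z$, formula \eqref{eq:scal} gives
\[
w_sR=t(s)\big(\kappa+O(\varepsilon)\big),
\]
where the error term is again supported in $K$. For small $\varepsilon>0$, this metric is complete, and its scalar curvature is non-negative everywhere and positive on $K\times(0,\pi)$. It is therefore not covered by the scalar-flat product $S\times\R$. \qed

\end{document}
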